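\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[textwidth=16.5cm,textheight=24cm,centering]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\vep}{\varepsilon}
\newcommand{\nb}{\nabla}
\newcommand{\rd}{\,\mathrm{d}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Near-equidiffusional flames]{On the high activation energy limit\\ for near-equidiffusional flames}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a rigorous derivation of the Matkowsky--Sivashinsky model for near-equidiffusional flames,
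\[
\partial_t u=\Delta u \ \text{ in }\{u>0\},\qquad |\nb u|=e^{S/2}\ \text{ on }\partial\{u>0\},\qquad \partial_tS-\Delta S=\ell\Delta u,
\]
from the thermo-diffusive system of combustion. The dimension, the reduced Lewis number $\ell\in\RR$, and the bounded Lipschitz initial data are arbitrary. We prove that the enthalpy $S$ and the Lipschitz constant of $u$ are bounded on every finite time interval, independently of the activation energy. The limits are \emph{global} weak solutions in the sense of domain variations, and they coincide with the classical solution for as long as the latter exists.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper is concerned with the free boundary system
\begin{equation}\label{eq:E}\tag{E}
\begin{cases}
\partial_t u-\Delta u=0 &\text{in }\{u>0\},\\
|\nb u|=e^{S/2} &\text{on }\partial\{u>0\},\\
\partial_t S-\Delta S=\ell\Delta u &\text{in }Q:=\RR^n\times(0,\infty),
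\end{cases}
\end{equation}
known as the \emph{near-equidiffusional flame} model. Here $u\ge0$ is the mass fraction of the reactant, $S$ is the reduced enthalpy, and $\ell\in\RR$ measures the difference between the diffusivities of mass and heat. The last equation holds across the free boundary (FB) in the sense of distributions, so it contains the jump condition $[\partial_\nu S]=-\ell[\partial_\nu u]$.

Matkowsky and Sivashinsky \cite{MS} obtained \eqref{eq:E} in 1979 from the thermo-diffusive system, by matched asymptotic expansions for large activation energy. It is a standard model for premixed flames, see \cite{BuLu}. Its interest comes from the coupling: planar fronts lose their stability to cellular flames for large positive $\ell$, and to pulsating flames for large negative $\ell$ (cf.\ \cite{Si}).

The rigorous theory of the limit has mostly dealt with the case $\ell=0$, in which the system decouples. For constant $S$ one finds the parabolic Bernoulli problem, studied by Berestycki, Caffarelli and Nirenberg \cite{BCN} (traveling waves), Caffarelli and V\'azquez \cite{CV}, and Caffarelli, Lederman and Wolanski \cite{CLW}. Weiss \cite{W03} identified the limits, for general data, as solutions in the sense of domain variations. Uniqueness is discussed in \cite{LVW,Kim,PY}. The case of a nonconstant caloric $S$ is due to Fern\'andez Bonder and Wolanski \cite{FW}; see \cite{FB} for a recent rate of convergence in the equidiffusional model.

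For unequal diffusivities, the results on the limit that we know of concern special solutions: planar waves \cite{BNS}, bifurcations from them \cite{GR}, waves in a strip \cite{DM}, and spherical flames \cite{LRW}. For \eqref{eq:E} itself, classical solutions near the planar wave were constructed by Brauner and Lunardi \cite{BrLu}. As far as we are aware, for $\ell\ne0$ both the convergence of general time-dependent solutions and the global solvability of \eqref{eq:E} with large data have remained open. We prove both.

\subsection{Main ideas and the notions of solution}
We follow the strategy that Audrito and Sanz-Perela \cite{AS}, building on \cite{CV,W03}, used for the parabolic Alt--Phillips equation. Optimal estimates are proved for a semilinear approximation, and the FB condition is carried to the limit inside the identity for domain variations. The system has no comparison principle and is not a gradient flow, and this raises three difficulties.

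\medskip

(A) The two basic estimates depend on each other. The equation for $u$ gives $|\nb u|\lesssim e^{\sup|S|/2}$. Since $S$ is a singular integral of order zero of $u$, its equation gives $|S|\lesssim1+|\ell|\log(2+\sup|\nb u|)$. These bounds close only for small $|\ell|$. Our main observation is that the \emph{sign} of the reaction term lets us replace the logarithm by its square root (Lemma \ref{lem:S}). The bounds then close for every $\ell$.

\medskip

(B) The energy identity contains $\partial_tS$, which is no better than $\partial_tu$. It enters linearly, however, and can be absorbed by the dissipation (Lemma \ref{lem:energy}).

\medskip

(C) Comparing a limit with a classical solution in $L^\infty$ again loses a logarithm, and the resulting inequality does not force the two to agree. We remove the loss by proving that the distance between them has decaying oscillation along the front (Lemma \ref{lem:osc}).

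\medskip

The first definition below extends to \eqref{eq:E} the notion of solution in \cite{W03}. The set $\Omega$ represents the fresh region.

\begin{defn}\label{def:weak}
A weak solution to \eqref{eq:E} is a triple $(u,S,\Omega)$, where $u\ge0$ and $S$ are continuous in $\overline Q$ and bounded for bounded times, and $\Omega\subset Q$ is a measurable set containing $\{u>0\}\cap Q$, such that:
\begin{itemize}
\item $\nb u$, $\partial_tu$ and $\nb S$ belong to $L^2_\loc(\overline Q)$;
\item $u$ is caloric in $\{u>0\}\cap Q$, and $\partial_tS-\Delta S=\ell\Delta u$ in $\mathcal D'(Q)$;
\item for every $\Phi\in C_c^\infty(Q;\RR^n)$,
\begin{equation}\label{eq:DV}
\int_Q|\nb u|^2\dv\Phi-2\nb u\cdot D\Phi\,\nb u-2\partial_tu\,\nb u\cdot\Phi+\chi_\Omega\dv(e^S\Phi)=0 .
\end{equation}
\end{itemize}
\end{defn}

\begin{defn}\label{def:classical}
A classical solution to \eqref{eq:E} in $[0,T]$ is a pair $(\varphi_+,\tilde S)$ of functions on $\RR^n\times[0,T]$ such that:
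\begin{itemize}
\item $\varphi$, $\nb\varphi$, $D^2\varphi$, $\partial_t\varphi$ are bounded and continuous, and $\inf(|\varphi|+|\nb\varphi|)>0$;
\item $\tilde S$ is bounded, continuous, and Lipschitz in $x$ uniformly in $t$;
\item $\varphi$ is caloric in $\{\varphi>0\}$, $|\nb\varphi|=e^{\tilde S/2}$ on $\{\varphi=0\}$, and $\partial_t\tilde S-\Delta\tilde S=\ell\Delta\varphi_+$ in distributions.
\end{itemize}
\end{defn}

\subsection{The thermo-diffusive system and the main results}
Let $\vep>0$ be the inverse of the reduced activation energy, and let $d:=1+\vep\ell$ be the inverse of the Lewis number. We always assume $\vep|\ell|\le\frac18$. The temperature $\Theta_\vep$ and the mass fraction $u_\vep$ solve
\begin{equation}\label{eq:P}\tag{P$_\vep$}
\begin{cases}
\partial_t\Theta_\vep-\Delta\Theta_\vep=\omega_\vep,\qquad \partial_tu_\vep-d\Delta u_\vep=-\omega_\vep&\text{in }Q,\\
\Theta_\vep=1-u_\circ+\vep S_\circ,\qquad u_\vep=u_\circ&\text{at }t=0,
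\end{cases}
\qquad\omega_\vep:=\frac{u_\vep}{2\vep^2}\,g_\vep\Big(\frac{\Theta_\vep-1}{\vep}\Big).
\end{equation}
On the kinetics we require that
\begin{equation}\label{eq:g}
g_\vep\in C^\infty(\RR),\qquad0\le g_\vep(s)\le e^s,\qquad g_\vep(s)\to e^s\ \text{ locally uniformly as }\vep\downarrow0 .
\end{equation}
This covers $g_\vep(s)=e^s$, the Arrhenius law $g_\vep(s)=\exp(s/(1+\vep as))$ with $a>0$ (extended by zero where $1+\vep as\le0$), and their cutoffs at an ignition temperature below $1$. The reduced enthalpy is
\begin{equation}\label{eq:Seq}
S_\vep:=\frac{\Theta_\vep+u_\vep-1}{\vep},\qquad\text{and it satisfies}\qquad\partial_tS_\vep-\Delta S_\vep=\ell\Delta u_\vep .
\end{equation}

\begin{thm}\label{thm:main}
Let $n\ge1$ and $\ell\in\RR$, assume \eqref{eq:g}, and let $u_\circ\ge0$ and $S_\circ$ be bounded and Lipschitz in $\RR^n$. Then \eqref{eq:P} has a unique global solution that is bounded for bounded times, and
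\begin{equation}\label{eq:main}
|S_\vep(x,t)|+\log\big(1+|\nb u_\vep(x,t)|\big)\le C\sqrt{\log(2+t)}\qquad\text{in }Q,
\end{equation}
where $C$ depends only on $n$, $\ell$, and the $W^{1,\infty}$ norms of $u_\circ$ and $S_\circ$.

Every sequence $\vep_j\downarrow0$ has a subsequence along which
\begin{equation}\label{eq:conv}
\begin{gathered}
(u_{\vep_j},S_{\vep_j})\to(u,S)\quad\text{locally uniformly in }\overline Q,\\
\nb u_{\vep_j}\to\nb u\quad\text{and}\quad\chi_{\{u_{\vep_j}\ge\vep_j\}}\to\chi_\Omega\quad\text{in }L^2_\loc(\overline Q),
\end{gathered}
\end{equation}
where $(u,S,\Omega)$ is a weak solution to \eqref{eq:E} with initial data $(u_\circ,S_\circ)$. Moreover:
\begin{enumerate}
\item[(i)] $(u,S)$ satisfies \eqref{eq:main} and the continuity estimates of Corollary \ref{cor:reg};
\item[(ii)] for a.e.\ $t>0$, the slice $\Omega_t$ has locally finite perimeter;
\item[(iii)] for a.e.\ $t>0$ and $\mathcal H^{n-1}$-a.e.\ $x\in\partial^*\Omega_t$, with $\nu$ the inner normal at $x$,
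\begin{equation}\label{eq:pointwise}
u(x+y,t)=e^{S(x,t)/2}\,(y\cdot\nu)_++o(|y|)\qquad\text{as }y\to0;
\end{equation}
\item[(iv)] the FB condition holds in the viscosity sense of Lemma \ref{lem:visc}.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:classical}
In the setting of Theorem \ref{thm:main}, suppose that \eqref{eq:E} has a classical solution $(\varphi_+,\tilde S)$ in $[0,T]$ with initial data $(u_\circ,S_\circ)$. Then, as $\vep\downarrow0$,
\[
u_\vep\to\varphi_+,\qquad\Theta_\vep\to1-\varphi_+,\qquad S_\vep\to\tilde S\qquad\text{locally uniformly in }\RR^n\times[0,T],
\]
and $\chi_{\{u_\vep\ge\vep\}}\to\chi_{\{\varphi>0\}}$ in $L^1_\loc(\RR^n\times[0,T])$.
\end{thm}

Theorem \ref{thm:main} is proved in Sections \ref{sec:reg}--\ref{sec:conv}, and Theorem \ref{thm:classical} in Section \ref{sec:classical}. We add two comments.

\medskip

$\bullet$ No smallness, symmetry, or monotonicity is assumed, so both unstable regimes are included. By \eqref{eq:main}, the burning rate $e^{S/2}$ can neither blow up nor vanish in finite time, whatever singularities the front develops. By Theorem \ref{thm:classical}, the same bound holds for every classical solution.

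\medskip

$\bullet$ After singularities have formed, we prove that $\{u>0\}\subset\Omega$, as in \cite{W03}, but not that the two sets coincide. They do coincide near any regular portion of the FB (Remark \ref{rem:FB}). Nor do we claim that the limit is unique after singularities: limit solutions can be non-unique already in the scalar problem \cite{PY}.

\subsection{Notation and terminology}
We write $\LL:=\partial_t-\Delta$, $G_t(x):=(4\pi t)^{-n/2}e^{-|x|^2/4t}$, $P_tf:=G_t*f$, and $\langle x\rangle:=(1+|x|^2)^{1/2}$. The operators $\nb$, $D$, $\dv$ act on $x$ only, and $C^{2,1}$ means $C^2$ in $x$ and $C^1$ in $t$. For $z_0=(x_0,t_0)$ we set $Q_r^-(z_0):=B_r(x_0)\times(t_0-r^2,t_0]$. If $\cR\subset\RR^{n+1}$ is closed, $\partial_p\cR$ is the set of $z\in\cR$ such that no $Q_r^-(z)$ is contained in $\cR$. The reduced boundary is denoted by $\partial^*$. In Sections \ref{sec:reg} and \ref{sec:energy}, constants $C$ have the same dependence as in \eqref{eq:main}, and constants $C_T$ may also depend on $T$.

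\section{Uniform regularity estimates}\label{sec:reg}

In this section and the next we drop the index $\vep$ from $u$, $S$, $\Theta$, $\omega$. By the standard semilinear theory, \eqref{eq:P} has a unique maximal solution with values in the bounded uniformly continuous functions. It is smooth for $t>0$, and its existence time $T_{\max}$ is infinite unless its sup norm blows up. The maximum principle gives $0\le u\le M:=\sup u_\circ$. With $Z:=u/\vep$, we have
\begin{equation}\label{eq:omega}
0\le\omega=\frac{Z}{2\vep}\,g_\vep(S-Z)\le\frac{e^S}{2\vep}\,Ze^{-Z}.
\end{equation}

We first bound $\nb u$ in terms of $S$. The gradient estimates of \cite{CV,AS} differentiate the equation, which here would bring in $\nb S$. We use instead a two-point maximum principle, in the manner of \cite{IL,AX}, for which \eqref{eq:omega} is enough.

\begin{lem}\label{lem:lip}
Let $T<T_{\max}$ and $K\ge1$. If $e^S\le K$ in $\RR^n\times[0,T]$, then $|\nb u|\le C\sqrt K$ in $\RR^n\times(0,T]$.
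\end{lem}

\begin{proof}
Set $U(x,t):=\vep^{-1}u(\vep\sqrt{d/K}\,x,\vep^2t/K)$. By \eqref{eq:omega}, $0\le-\LL U\le\frac12Ue^{-U}\le e^{-U/2}$. Write $U=\phi(v)$, where $\phi(0)=0$ and $\phi'(v)=2\exp(1-e^{-v})$. On $[0,\infty)$ we have $2\le\phi'\le2e$ and $\phi''=e^{-v}\phi'$. Hence $v$ is bounded and nonnegative, and
\begin{equation}\label{eq:v}
e^{-v}\big(|\nb v|^2-1\big)\le\LL v\le e^{-v}|\nb v|^2 .
\end{equation}
Let $\Lambda:=\max\{2,\|\nb v(\cdot,0)\|_\infty\}\le C$ and $p(r):=\Lambda r+1-e^{-\Lambda r}$. We claim that
\[
v(x,t)-v(y,t)\le p(|x-y|).
\]
This gives $|\nb U|\le4e\Lambda$, and the lemma follows by scaling back.

If the claim fails, then for all small $\kappa>0$ the function $v(x,t)-v(y,t)-p(|x-y|)-\kappa\langle x\rangle$ attains a positive maximum. At the maximum point, $t>0$, $r:=|x-y|>0$, and $v(x)\ge v(y)+\Lambda r$. With $\xi:=(x-y)/r$ we have
\[
\nb v(y)=p'(r)\xi,\qquad\nb v(x)=p'(r)\xi+O(\kappa),\qquad\partial_tv(x)\ge\partial_tv(y).
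\]
Add the second derivatives in the directions $(\xi,-\xi)$ and $(\xi_i,\xi_i)$, where the $\xi_i$ form an orthonormal basis of $\xi^\perp$. This gives $\Delta v(x)-\Delta v(y)\le4p''(r)+n\kappa$. Since $\Lambda\le p'\le2\Lambda$ and $p''=-\Lambda^2e^{-\Lambda r}$, \eqref{eq:v} yields
\[
0\le-4\Lambda^2e^{-\Lambda r}-\Lambda^2e^{-v(y)}\big(1-e^{-\Lambda r}\big)+e^{-v(y)}+C\kappa\le(1-\Lambda^2)e^{-v(y)}+C\kappa .
\]
As $v$ is bounded, this is impossible for small $\kappa$.
\end{proof}

The next lemma is the key estimate. Comparing the heat kernels of the two diffusivities is a known way to control the temperature at fixed activation energy; see \cite{MP,HLV}, and \cite{CX} for slowly growing bounds at large times. Here we need to control their difference divided by $\vep$, down to small scales.

\begin{lem}\label{lem:S}
Let $T<T_{\max}$. If $|\nb u|\le L$ in $\RR^n\times(0,T]$, then $|S|\le C\sqrt{\log(2+L^2T)}$ in the same set.
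\end{lem}

\begin{proof}
Fix $(x,t)$ with $t\le T$, and for $a>0$ define
\[
I_a:=\int_0^t\big(P_{a\sigma}\omega(\cdot,t-\sigma)\big)(x)\rd\sigma\ge0 .
\]
The derivative of $\sigma\mapsto P_{a\sigma}u(t-\sigma)$ is $(a-d)\Delta P_{a\sigma}u(t-\sigma)+P_{a\sigma}\omega(t-\sigma)$. Therefore
\[
I_a=P_{at}u_\circ(x)-u(x,t)-(a-d)\int_0^t\big(\Delta P_{a\sigma}u(t-\sigma)\big)(x)\rd\sigma .
\]
We use this with $a=d$ and $a=4$. Since $|\Delta P_{4\sigma}u|\le C\min\{M/\sigma,L/\sqrt\sigma\}$, we obtain
\begin{equation}\label{eq:I}
I_d\le M,\qquad I_4\le C\log(2+L^2T).
\end{equation}

Let $k_\sigma:=(G_\sigma-G_{d\sigma})/\vep$. Adding Duhamel's formulas for $\Theta$ and $u$ gives
\begin{equation}\label{eq:Srep}
S(t)=P_tS_\circ-k_t*u_\circ+\int_0^tk_\sigma*\omega(t-\sigma)\rd\sigma .
\end{equation}
We have $\partial_aG_{a\sigma}(y)=\frac1a\big(\frac{|y|^2}{4a\sigma}-\frac n2\big)G_{a\sigma}(y)$ and $|d-1|=\vep|\ell|\le\frac18$. By the mean value theorem, and since $\frac1{8d}+\frac1{32}<\frac15<\frac1{4a}$ for $a$ between $1$ and $d$,
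\[
|k_\sigma(y)|\le C\sigma^{-n/2}e^{-|y|^2/5\sigma}\le C\,G_{d\sigma}(y)^{1/2}\,G_{4\sigma}(y)^{1/2}.
\]
In particular $\|k_t\|_{L^1}\le C$. Because $\omega\ge0$, we may apply the Cauchy--Schwarz inequality with respect to the measure $\omega\rd y\rd\sigma$ in \eqref{eq:Srep}. Thus $|S(x,t)|\le C+C(I_dI_4)^{1/2}$, and \eqref{eq:I} concludes the proof.
\end{proof}

\begin{prop}\label{prop:global}
We have $T_{\max}=\infty$, and \eqref{eq:main} holds.
\end{prop}

\begin{proof}
Let $T<T_{\max}$ and $m:=\sup_{\RR^n\times[0,T]}|S|<\infty$. By Lemma \ref{lem:lip}, we may take $L=Ce^{m/2}$ in Lemma \ref{lem:S}. Then $m^2\le C(m+\log(2+T))$, so that $m\le C\sqrt{\log(2+T)}$. In particular, $\Theta=1-u+\vep S$ cannot blow up in finite time.
\end{proof}

\begin{rem}
If $\ell\ge0$, then $G_\sigma\le d^{n/2}G_{d\sigma}$, as observed in \cite{MP}, and so $k_\sigma\le CG_{d\sigma}$. In this case \eqref{eq:I}, \eqref{eq:Srep} and Lemma \ref{lem:lip} bound $S$ from above, and $|\nb u|$, uniformly in time.
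\end{rem}

\begin{cor}\label{cor:reg}
Let $T>0$. In $\RR^n\times[0,T]$ we have
\[
|u(x,t)-u(y,s)|+|S(x,t)-S(y,s)|^2\le C_T\big(|x-y|+|t-s|^{1/2}\big).
\]
Moreover, $\int_0^T\int_{B_1(x)}(\omega+|\nb S|^2)\le C_T$ for every $x\in\RR^n$.
\end{cor}

\begin{proof}
As in \cite[Section 3]{AS}, a power of $u$ solves a heat equation with bounded right-hand side. Indeed, by \eqref{eq:omega} and \eqref{eq:main},
\begin{equation}\label{eq:u2}
(\partial_t-d\Delta)u^2=-2u\omega-2d|\nb u|^2\ge-C_T .
\end{equation}
Hence $u(t+\sigma)^2\ge P_{d\sigma}(u(t)^2)-C_T\sigma\ge(P_{d\sigma}u(t))^2-C_T\sigma$. We also have $u(t+\sigma)\le P_{d\sigma}u(t)$ and $|P_{d\sigma}u(t)-u(t)|\le C_T\sqrt\sigma$. The estimate for $u$ follows.

By \eqref{eq:Seq},
\begin{equation}\label{eq:Sduh}
S(t)=P_tS_\circ+\ell\int_0^t\Delta P_\sigma u(t-\sigma)\rd\sigma .
\end{equation}
The integral is the divergence of the heat potential of the bounded field $\nb u$. It is therefore parabolically H\"older continuous with any exponent less than $1$, which gives the estimate for $S$. The bound on $\nb S$ is Caccioppoli's inequality for \eqref{eq:Seq}. The bound on $\omega$ follows from $I_d\le M$ at the point $(x,T+1)$.
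\end{proof}

\section{Energy estimates for the thermo-diffusive system}\label{sec:energy}

We introduce the potential of the reaction and its derivative with respect to $S$:
\[
B:=\int_0^Zz\,g_\vep(S-z)\rd z,\qquad B':=\int_0^Zz\,g_\vep'(S-z)\rd z=\int_0^Zg_\vep(S-z)\rd z-Zg_\vep(S-Z).
\]
By \eqref{eq:g}, both are bounded by $C_T$ for $t\le T$. Every first derivative $\partial$ in space or time satisfies
\begin{equation}\label{eq:chain}
\partial B=2\omega\,\partial u+B'\,\partial S .
\end{equation}
Together with the equation for $u$, this gives the energy identity
\begin{equation}\label{eq:energy}
\partial_t\big(d|\nb u|^2+B\big)=2d\dv(\partial_tu\,\nb u)-2(\partial_tu)^2+B'\partial_tS .
\end{equation}

\begin{lem}\label{lem:energy}
For every $T>0$ and $x\in\RR^n$, we have $\int_0^T\int_{B_1(x)}\big((\partial_tu)^2+|\partial_tS|\big)\le C_T$.
\end{lem}

\begin{proof}
Let $\|f\|_*:=\sup_x\|f\|_{L^2(B_1(x)\times(0,T))}$ and $X:=\|\partial_tu\|_*$. For fixed $\vep$, both $\omega$ and $\nb u$ are bounded, so $X<\infty$ by the local energy estimate for the heat equation. Differentiating \eqref{eq:Sduh} in the sense of distributions, we get
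\[
\partial_tS=\Delta P_t(S_\circ+\ell u_\circ)+\ell\,\mathcal K(\partial_tu),\qquad\mathcal Kf(t):=\Delta\int_0^tP_\sigma f(t-\sigma)\rd\sigma .
\]
The first term is bounded by $Ct^{-1/2}$. The operator $\mathcal K$ has symbol $-|\xi|^2/(i\tau+|\xi|^2)$, so it is bounded on $L^2$. Its kernel satisfies $|\Delta G_\sigma(y)|\le C_Te^{-|y|}$ for $|y|\ge1$ and $\sigma\le T$. Splitting $f$ into its parts inside and outside $B_2(x)$, we find $\|\mathcal Kf\|_*\le C_T\|f\|_*$. Consequently,
\[
\int_0^T\int_{B_1(x)}|\partial_tS|\le C_T(1+X)\qquad\text{for every }x.
\]
Now multiply \eqref{eq:energy} by a cutoff that equals $1$ in $B_1(x)$ and is supported in $B_2(x)$, and integrate. Since $\nb u$, $B$ and $B'$ are bounded, we get $X^2\le C_T(1+X)$, and thus $X\le C_T$.
\end{proof}

\section{Passage to the free boundary problem}\label{sec:conv}

We now prove the remaining assertions of Theorem \ref{thm:main}. Given $\vep_j\downarrow0$, we write $u_j$, $S_j$, $\omega_j$, $d_j$, and so on, and we pass to subsequences without relabeling. By Corollary \ref{cor:reg} and Lemma \ref{lem:energy}, we may assume that $(u_j,S_j)\to(u,S)$ locally uniformly in $\overline Q$, and that $\nb u_j$, $\partial_tu_j$, $\nb S_j$ converge weakly in $L^2_\loc(\overline Q)$. Property (i), the equation for $S$, and formula \eqref{eq:Sduh} pass to the limit. By \eqref{eq:omega}, $\omega_j\to0$ locally uniformly in $\{u>0\}$, so $u$ is caloric there.

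\subsection{Strong convergence of the gradients and of the potential}
The first lemma is obtained as in \cite[Section 4]{AS}.

\begin{lem}\label{lem:strong}
We have $\nb u_j\to\nb u$ in $L^2_\loc(\overline Q)$.
\end{lem}

\begin{proof}
By \eqref{eq:omega}, $u_j\omega_j\le\sqrt{\vep_j}\,\omega_j+C_T\sup\{Z^2e^{-Z}:Z\ge\vep_j^{-1/2}\}$, which tends to zero in $L^1_\loc$. Hence \eqref{eq:u2} gives, for $\eta\in C_c^\infty(Q)$,
\[
\int_Q|\nb u_j|^2\eta\to\frac12\int_Qu^2(\partial_t\eta+\Delta\eta).
\]
Test the equation $\LL u=0$ in $\{u>0\}$ with $(u-\sigma)_+\eta$ and let $\sigma\downarrow0$. This shows that the right-hand side equals $\int_Q|\nb u|^2\eta$. Since the gradients are bounded and converge weakly, they converge strongly.
\end{proof}

In the next proof, compactness in time comes from the energy identity. This argument is due to Weiss \cite{W03}.

\begin{lem}\label{lem:chi}
There is a measurable set $\Omega\supset\{u>0\}\cap Q$ such that, along a subsequence,
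\[
\chi_{\{u_j\ge\vep_j\}}\to\chi_\Omega,\qquad B_j\to e^S\chi_\Omega,\qquad B_j'\to e^S\chi_\Omega\qquad\text{in }L^2_\loc(\overline Q).
\]
For a.e.\ $t>0$, the set $\Omega_t$ has locally finite perimeter.
\end{lem}

\begin{proof}
We work in a bounded subset of $\overline Q$. All the functions in the statement are bounded, so it suffices to prove convergence in $L^1$.

Let $0<a<b$. By \eqref{eq:g}, for large $j$ we have $\omega_j\ge c/\vep_j$ on $\{a\le Z_j\le b\}$, with $c>0$ independent of $j$. By Corollary \ref{cor:reg}, the measure of this set tends to zero. Fix a smooth $\vartheta:\RR\to[0,1]$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$, and let $\chi_j:=\vartheta(Z_j)$. Then $\chi_j-\chi_{\{u_j\ge\vep_j\}}\to0$ in $L^1$. Moreover $|\nb\chi_j|\le C\omega_j$ for large $j$, so $\nb\chi_j$ is bounded in $L^1$.

Let $H(Z):=\int_0^Zze^{-z}\rd z$, so that $H(0)=0$ and $H(\infty)=1$. By \eqref{eq:g}, both $B_j-e^SH(Z_j)$ and $B_j'-e^SH(Z_j)$ tend to zero uniformly. By the previous paragraph,
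\begin{equation}\label{eq:Bchi}
B_j-e^S\chi_j\to0\quad\text{and}\quad B_j'-e^S\chi_j\to0\qquad\text{in }L^1.
\end{equation}

Let $\eta_r$ be a mollifier in $x$. By \eqref{eq:energy} and Lemma \ref{lem:energy}, for fixed $r$ the sequence $\eta_r*(d_j|\nb u_j|^2+B_j)$ is bounded in $W^{1,1}$ in space and time, hence precompact in $L^1$. By Lemma \ref{lem:strong} and \eqref{eq:Bchi}, $\eta_r*(e^S\chi_j)$ is precompact too. Since $S$ is continuous and $\nb\chi_j$ is bounded in $L^1$, we have $\eta_r*(e^S\chi_j)-e^S\chi_j\to0$ in $L^1$ as $r\downarrow0$, uniformly in $j$. So $\chi_j$ is precompact in $L^1$.

Any limit is a characteristic function, equal to $1$ on $\{u>0\}$. The last assertion follows from the bound on $\nb\chi_j$ by lower semicontinuity.
\end{proof}

\subsection{The limit equation and the free boundary condition}

\begin{lem}
The triple $(u,S,\Omega)$ satisfies \eqref{eq:DV}, and so it is a weak solution to \eqref{eq:E}.
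\end{lem}

\begin{proof}
Multiply the equation for $u_j$ by $2\nb u_j\cdot\Phi$, use \eqref{eq:chain}, and integrate by parts:
\[
\int_Q\big(d_j|\nb u_j|^2+B_j\big)\dv\Phi-2d_j\nb u_j\cdot D\Phi\,\nb u_j-2\partial_tu_j\,\nb u_j\cdot\Phi+B_j'\,\nb S_j\cdot\Phi=0 .
\]
By Lemmas \ref{lem:strong} and \ref{lem:chi}, each product contains at most one factor that converges only weakly. We may therefore let $j\uparrow\infty$.
\end{proof}

\begin{rem}\label{rem:FB}
Suppose that, in a cylinder, $\{u>0\}$ is the region above a smooth graph $x_n=f(x',t)$. Below the graph $S$ is smooth and \eqref{eq:DV} gives $\nb\chi_\Omega=0$, so there $\chi_\Omega=\chi^-(t)\in\{0,1\}$. Integrating by parts in \eqref{eq:DV}, we find $|\nb u|^2=e^S(1-\chi^-)$ on the graph for a.e.\ $t$. By Hopf's lemma the left-hand side is positive. Thus $\chi^-=0$, and the FB condition holds classically.
\end{rem}

For property (iii) we use the monotonicity formula of Weiss \cite{W98}, in the form given in \cite[Section 3]{KW}. Let $v\ge0$ be Lipschitz in $\RR^n$ and harmonic in $\{v>0\}$. Let $\chi\ge\chi_{\{v>0\}}$ be a characteristic function such that
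\begin{equation}\label{eq:stat}
\int(|\nb v|^2+\chi)\dv\Phi-2\nb v\cdot D\Phi\,\nb v=0\qquad\text{for all }\Phi\in C_c^\infty(\RR^n;\RR^n).
\end{equation}
Then $W(r):=r^{-n}\int_{B_r}(|\nb v|^2+\chi)-r^{-n-1}\int_{\partial B_r}v^2$ is locally absolutely continuous, and $W'(r)=2r^{-n-2}\int_{\partial B_r}(v-y\cdot\nb v)^2$ for a.e.\ $r$.

\begin{lem}
Property (iii) of Theorem \ref{thm:main} holds.
\end{lem}

\begin{proof}
\emph{Step 1: Blow-up.} For a.e.\ $t$, the functions $\partial_tu(t)$ and $\nb S(t)$ belong to $L^2_\loc$, the set $\Omega_t$ has locally finite perimeter, and \eqref{eq:DV} holds on the slice. Fix such a $t$. By \cite[Section 2.4]{EG}, $\mathcal H^{n-1}$-a.e.\ $x$ satisfies
\[
r^{1-n}\int_{B_r(x)}\big((\partial_tu)^2+|\nb S|^2\big)\to0\qquad\text{as }r\downarrow0 .
\]
Take such an $x$ in $\partial^*\Omega_t$, so that $u(x,t)=0$, and assume $\nu=e_n$. Set $v_r(y):=e^{-S(x,t)/2}u(x+ry,t)/r$. Then $\Delta v_r=f_r$ in $\{v_r>0\}$, with $f_r\to0$ in $L^2_\loc$. The gradients of $y\mapsto S(x+ry,t)$ also tend to zero in $L^2_\loc$.

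Let $v$ be a locally uniform limit of $v_r$ along a sequence $r\downarrow0$. It is Lipschitz, harmonic in $\{v>0\}$, and zero in $\{y_n\le0\}$. Testing with $(v_r-\sigma)_+\eta$ and letting $\sigma\downarrow0$ gives
\[
\int|\nb v_r|^2\eta=\int\tfrac12v_r^2\Delta\eta-f_rv_r\eta ,
\]
and $v$ satisfies the same identity without $f_r$. Hence $\nb v_r\to\nb v$ in $L^2_\loc$, and $v$ satisfies \eqref{eq:stat} with $\chi=\chi_{\{y_n>0\}}$.

\smallskip
\emph{Step 2: We show that $v=(y_n)_+$.} Suppose first that $v$ is $1$-homogeneous. Then $v=\alpha(y_n)_+$ for some $\alpha\ge0$. This is clear if $n=1$. If $n\ge2$, the trace of $v$ on the upper hemisphere belongs to $H_0^1$ and satisfies $\int|\nb_{\mathrm{tan}}v|^2=(n-1)\int v^2$, and $n-1$ is the first Dirichlet eigenvalue. Now \eqref{eq:stat} forces $\alpha=1$.

In general, $W$ is bounded and monotone. By the compactness argument of Step 1, the blow-ups and blow-downs of $v$ at the origin have the same properties as $v$, and their $W$ is constant. They are thus homogeneous, and equal to $(y_n)_+$. It follows that $W(0^+)=W(\infty)$, so $v$ itself is homogeneous. Every limit of $v_r$ is therefore $(y_n)_+$, which is \eqref{eq:pointwise}.
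\end{proof}

\subsection{Viscosity inequalities}
As in \cite{AS}, we regard $\{u_j\ge\vep_j\}$ as the positivity set of $u_j$. Its upper limit
\[
F:=\bigcap_{k}\overline{\bigcup_{j\ge k}\{u_j\ge\vep_j\}}\subset\overline Q
\]
is closed. It contains $\{u>0\}$ and, up to a null set, $\Omega$. Relaxed positivity sets of this kind appear in the viscosity theory of the scalar problem, see \cite{Kim}.

\begin{lem}\label{lem:visc}
Let $z_0=(x_0,t_0)\in Q$, and let $\psi$ be $C^{2,1}$ near $z_0$.
\begin{enumerate}
\item[(a)] Suppose that $z_0\in F$ is a local maximum point of $u-\psi$ on $F\cap\{t\le t_0\}$, and that $\LL\psi(z_0)>0$. Then $u(z_0)=0$ and $|\nb\psi(z_0)|\ge e^{S(z_0)/2}$.
\item[(b)] Suppose that $z_0$ is a local minimum point of $u-\psi$ on $\{t\le t_0\}$, and that $\LL\psi(z_0)<0$. Then $u(z_0)=0$ and $|\nb\psi(z_0)|\le e^{S(z_0)/2}$.
\end{enumerate}
Moreover, $F\cap\{t=0\}\subset\supp u_\circ\times\{0\}$.
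\end{lem}

\begin{proof}
In both cases $u(z_0)=0$, because $u$ is caloric where it is positive. After adding $\pm(|x-x_0|^4+(t-t_0)^2)$ to $\psi$, we may assume that the extremum is strict. We use the following computation. If $\Psi$ is smooth, $\Psi'>0$, and $h:=((\Psi')^{-2})'$, then $v_j:=\vep_j\Psi(Z_j)$ satisfies
\begin{equation}\label{eq:vj}
\partial_tv_j-d_j\Delta v_j=\Psi'(Z_j)\Big(\frac{d_j}{2\vep_j}h(Z_j)|\nb v_j|^2-\omega_j\Big).
\end{equation}

\emph{Step 1: Proof of (b).} Suppose that $\lambda|\nb\psi(z_0)|^2>e^{S(z_0)}$ for some $\lambda\in(0,1)$. Choose $\Psi(0)=0$ and $\Psi'=(1-\lambda+\lambda H)^{-1/2}$, so that $h(Z)=\lambda Ze^{-Z}$. Since $\Psi(Z)-Z$ is bounded on $[0,\infty)$, $v_j\to u$ locally uniformly. Hence $v_j-\psi$ has local minima on $\{t\le t_0\}$ at points $z_j\to z_0$. For large $j$, \eqref{eq:vj} and \eqref{eq:omega} give $\partial_t\psi-d_j\Delta\psi\ge0$ at $z_j$. This contradicts $\LL\psi(z_0)<0$.

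\smallskip
\emph{Step 2: $Z_j\to0$ locally uniformly in $Q\setminus F$.} Near a point of $Q\setminus F$ we have $Z_j<1$ for large $j$, and thus $(\partial_t-d_j\Delta+c\vep_j^{-2})Z_j\le0$ for some $c>0$. In any cylinder $Q_r^-(x',t')$ in this neighborhood, compare $Z_j$ with the supersolution $r^{-2}(|x-x'|^2+t'-t+C\vep_j^2)$. This gives $Z_j(x',t')\le C\vep_j^2/r^2$.

\smallskip
\emph{Step 3: Proof of (a).} Suppose that $|\nb\psi(z_0)|<q<e^{S(z_0)/2}$. Choose $0\le h\in C_c^\infty((0,\infty))$ such that
\[
\int h=1,\qquad\kappa:=\min\supp h<1,\qquad q^2h(Z)<e^{S(z_0)}Ze^{-Z}\ \text{ on }\supp h.
\]
By \eqref{eq:g}, in a small closed ball $\mathcal B\subset Q$ centered at $z_0$ and for large $j$,
\begin{equation}\label{eq:ball}
2\vep_j\omega_j\ge q^2h(Z_j),\qquad d_j|\nb\psi|^2\le q^2,\qquad\partial_t\psi-d_j\Delta\psi>0 .
\end{equation}
Let $\Psi(Z):=\int_1^Z(\int_0^zh)^{-1/2}\rd z$ for $Z>\kappa$, and $\Psi:=-\infty$ on $[0,\kappa]$. Then $\Psi(Z)\to-\infty$ as $Z\downarrow\kappa$, $\Psi(Z)\le Z+C$, and $\Psi(Z)\ge Z-1$ for $Z\ge1$. By Step 2, the upper semicontinuous function $v^*(z):=\limsup_{j\to\infty,\,z'\to z}v_j(z')$ equals $u$ on $F\cap Q$ and $-\infty$ on $Q\setminus F$.

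Set $\psi_N:=\psi+N(t-t_0)_+^2$. Since the maximum at $z_0$ is strict, for $N$ large we have $\max_{\partial\mathcal B}(v^*-\psi_N)<(v^*-\psi_N)(z_0)$. So, for infinitely many $j$, $v_j-\psi_N$ has a finite maximum at an interior point of $\mathcal B$. At that point, \eqref{eq:vj} and the first two inequalities in \eqref{eq:ball} give $\partial_t\psi_N-d_j\Delta\psi_N\le0$. As $\partial_t\psi_N\ge\partial_t\psi$, this contradicts the third.

\smallskip
\emph{Step 4: The initial time.} Suppose that $z_0=(x_0,0)\in F$ and $u_\circ=0$ near $x_0$. Take $\psi:=|x-x_0|^2+(2n+1)t$, and define $v_j$ as in Step 3. Near $z_0$ we have $v^*\le u\le P_tu_\circ\le t$, while $v^*(z_0)=0$. Thus $v^*-\psi$ has a strict local maximum in $\overline Q$ at $z_0$. Since $v_j(\cdot,0)=-\infty$ near $x_0$, the nearby maxima of $v_j-\psi$ occur at positive times. We reach the same contradiction as in Step 3.
\end{proof}

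This completes the proof of Theorem \ref{thm:main}.

\section{Classical solutions and the proof of Theorem \ref{thm:classical}}\label{sec:classical}

Let $(u,S,\Omega)$ be any limit as in \eqref{eq:conv}, and let $F$ be the associated set. It suffices to prove that, for every $t_1<T$,
\begin{equation}\label{eq:ind}
u=\varphi_+\quad\text{and}\quad F\subset\{\varphi\ge0\}\qquad\text{in }\RR^n\times[0,t_1].
\end{equation}
Indeed, $\tilde S$ is given by \eqref{eq:Sduh} with $\varphi_+$ in place of $u$, by uniqueness of bounded solutions to the heat equation, and $\{\varphi=0\}$ is a null set. So \eqref{eq:ind} identifies every subsequential limit.

By Lemma \ref{lem:visc}, \eqref{eq:ind} holds for $t_1=0$. We assume it for some $t_1$ and prove it up to any time $t_0=t_1+\rho^2<T$ with $\rho\le\rho_0$. In this section the constants $C$, $c$, $\rho_0$ may depend on $n$, $\ell$, $T$ and the classical solution, but not on $t_1$ or $\rho$. We decrease $\rho_0$ finitely many times.

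Let $\Sigma:=\RR^n\times[t_1,t_0]$, $w:=u-\varphi$, and $\Gamma:=F\cap\{u=0\}\cap\Sigma$. Define
\[
\delta:=\max\Big\{0,\ \sup_{F\cap\Sigma}w,\ -\inf_\Sigma w\Big\},\qquad\mu:=\delta+\sup_\Gamma|S-\tilde S| ,
\]
where the last supremum is $0$ if $\Gamma$ is empty. Both quantities are nondecreasing in $\rho$. Note that $\varphi\ge-\delta$ on $F\cap\Sigma$ and $|\varphi|\le\delta$ on $\Gamma$. If $\delta=0$, then \eqref{eq:ind} holds up to $t_0$. We therefore assume $\delta>0$ and seek a contradiction.

\subsection{Barriers}

\begin{lem}\label{lem:rough}
We have $\mu\le C\rho$.
\end{lem}

\begin{proof}
The function $E:=u-\varphi_+$ vanishes for $t\le t_1$, and it is Lipschitz in $x$ and $\frac12$-H\"older in $t$. Hence $|E|\le C\rho$ in $\Sigma$. Moreover,
\begin{equation}\label{eq:diff}
(S-\tilde S)(t)=\ell\int_0^{t-t_1}\Delta P_\sigma E(t-\sigma)\rd\sigma,\qquad|\Delta P_\sigma E|\le C\sigma^{-1/2},
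\end{equation}
so $|S-\tilde S|\le C\rho$ in $\Sigma$. It remains to prove that $\varphi\ge-C\rho$ on $F\cap\Sigma$.

Suppose that $(\bar x,\bar t)\in F\cap\Sigma$ and $\varphi(\bar x,t_1)<-N\rho$, with $N$ large. Let $k:=\sqrt{4n+2}$ and $\cR:=\overline{B_{k\rho}(\bar x)}\times[t_1,t_0]$. Since $\varphi(\cdot,t_1)<0$ in $B_{cN\rho}(\bar x)$, the set $F$ does not meet the bottom of $\cR$, and $u(t)\le P_{t-t_1}\varphi_+(t_1)\le C\rho/N$ in $\cR$. Fix $0<q<\inf_{t\le T}e^{S/2}$ and let
\[
\psi:=\frac{q}{2k\rho}\big(|x-\bar x|^2+(2n+1)(t-t_1)\big).
\]
Then $\psi\ge qk\rho/2$ on the lateral boundary of $\cR$, whereas $\psi(\bar x,\bar t)\le qk\rho/4$. For large $N$, the maximum of $u-\psi$ on $F\cap\cR$ is thus attained outside $\partial_p\cR$. Since $\LL\psi>0$ and $|\nb\psi|\le q$ in $\cR$, this contradicts Lemma \ref{lem:visc}(a).
\end{proof}

In particular, $\delta$ is small. On $\{|\varphi|\le\delta\}$ we then have $|\nb\varphi|\ge c$, and each point of this set is within distance $C\delta$ of $\{\varphi=0\}$ in its own time slice. Since $\tilde S$ and $\nb\varphi$ are Lipschitz in $x$,
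\begin{equation}\label{eq:slope}
\big|e^{S/2}-|\nb\varphi|\big|\le C\mu\qquad\text{on }\Gamma .
\end{equation}
The next lemma says that $w$ behaves like a caloric function with Neumann data of size $\mu$.

\begin{lem}\label{lem:CP}
There is $C_1>0$ with the following property. Let $\cR\subset\Sigma$ be closed and $h\in C^{2,1}$. Assume that either $\cR$ is compact or $h\to\infty$ as $|x|\to\infty$, and that
\begin{equation}\label{eq:barrier}
\LL h>0\ \text{ in }\cR,\qquad|\nb\varphi+\nb h|\le|\nb\varphi|-C_1\mu\ \text{ in }\cR\cap\{|\varphi|\le\delta\}.
\end{equation}
Let $a,b\in\RR$.
\begin{enumerate}
\item[(a)] If $w\le b+h$ on $F\cap\partial_p\cR$, then $w\le b+h+C\delta^2$ on $F\cap\cR$.
\item[(b)] If $w\ge a-h$ on $\partial_p\cR$ and $a-h\le\delta$ in $\cR$, then $w\ge a-h-C\delta^2$ in $\cR$.
\end{enumerate}
\end{lem}

\begin{proof}
We first correct $\varphi$, which need not be caloric in $\{\varphi<0\}$. Fix $\beta\in C_c^2(\RR)$ with $\beta(s)=-(1-s)_+^3$ for $s\ge-1$, and let $h_0:=A\delta^2\beta(\varphi/\delta)$. Then
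\[
\LL h_0=A\delta\beta'(\varphi/\delta)\LL\varphi-A\beta''(\varphi/\delta)|\nb\varphi|^2 .
\]
This is nonnegative in $\{\varphi>0\}$, and at least $A(c-C\delta)$ in $\{-\delta\le\varphi\le0\}$. For a suitable $A$ we therefore have
\[
\LL h_0\ge|\LL\varphi|\ \text{ in }\{\varphi\ge-\delta\},\qquad|h_0|\le C\delta^2,\qquad|\nb h_0|\le C\delta .
\]
We prove (a) and (b) with the error $2\sup|h_0|$.

If (a) fails, let $\psi:=\varphi+h_0+h$. The maximum of $u-\psi$ on $F\cap\cR$ is attained at some $z\notin\partial_p\cR$. There $\varphi\ge-\delta$, so $\LL\psi>0$. Lemma \ref{lem:visc}(a) gives $z\in\Gamma$ and $|\nb\psi|\ge e^{S/2}$ at $z$. But $|\nb\psi|\le|\nb\varphi|-C_1\mu+C\delta$ at $z$, which contradicts \eqref{eq:slope} if $C_1$ is large.

If (b) fails, let $\psi:=\varphi-h_0-h$. The minimum of $u-\psi$ on $\cR$ is attained at a point $z$ where $w<a-h\le\delta$. Thus $z\notin\partial_p\cR$, $\varphi(z)>-\delta$, and $\LL\psi(z)<0$. Lemma \ref{lem:visc}(b) gives $u(z)=0$, whence $|\varphi(z)|\le\delta$, and $|\nb\psi|\le e^{S/2}$ at $z$. On the other hand,
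\[
|\nb\psi|\ge2|\nb\varphi|-|\nb\varphi+\nb h|-C\delta\ge|\nb\varphi|+C_1\mu-C\delta\qquad\text{at }z.
\]
In particular $\nb\psi(z)\ne0$. Since $u\ge\psi-\psi(z)$ in $\cR$, we get $z\in\overline{\{u>0\}}\subset F$. So $z\in\Gamma$, and again we contradict \eqref{eq:slope}.
\end{proof}

\begin{lem}\label{lem:sup}
We have $\delta\le C\rho\mu$.
\end{lem}

\begin{proof}
We apply Lemma \ref{lem:CP} with $\cR=\Sigma$, $a=b=0$, and
\[
h:=A\mu\rho\Big(1-\tanh\frac\varphi\rho+A'\,\frac{t-t_1}{\rho^2}\Big)+\kappa\langle x\rangle\ge0 .
\]
Since $|\LL\tanh(\varphi/\rho)|\le C\rho^{-2}$, we have $\LL h>0$ if $A'$ is a large constant and $\kappa>0$ is small. Also,
\[
\nb\varphi+\nb h=\big(1-A\mu\tanh'(\varphi/\rho)\big)\nb\varphi+O(\kappa).
\]
Where $|\varphi|\le\delta$, Lemma \ref{lem:rough} gives $\tanh'(\varphi/\rho)\ge c$. So \eqref{eq:barrier} holds if $A$ is a large constant, $\kappa$ is small, and $\rho_0$ is so small that $A\mu\le1$. The conditions at $t=t_1$ follow from \eqref{eq:ind}. Letting $\kappa\downarrow0$, we get $\delta\le C\rho\mu+C\delta^2\le C\rho\mu$.
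\end{proof}

\subsection{Decay of the oscillation}
Fix $z_0=(x_0,t_0)\in\Gamma$, and choose coordinates in which $\nb\varphi(z_0)$ points along $e_n$. The bounds on $\varphi$ give, at the point $(x_0+y,t_0-\sigma)$,
\begin{equation}\label{eq:taylor}
\big|\varphi-|\nb\varphi(z_0)|\,y_n\big|\le\delta+C(|y|^2+\sigma),\qquad|\nb\varphi-\nb\varphi(z_0)|\le C(|y|+\sqrt\sigma).
\end{equation}
Let $N$ be a large constant. For $r\ge N\delta$, set
\[
a(r):=\inf_{Q_r^-(z_0)\cap\Sigma}w,\qquad b(r):=\sup_{F\cap Q_r^-(z_0)\cap\Sigma}w,\qquad J(r):=b(r)-a(r).
\]
The cylinder contains points of $\Sigma$ where $\varphi>\delta$, and hence $u>0$. Thus $-\delta\le a(r)\le b(r)\le\delta$, and
\begin{equation}\label{eq:trap}
(\varphi+a(r))_+\le u\le(\varphi+b(r))_+\qquad\text{in }Q_r^-(z_0)\cap\Sigma .
\end{equation}
The following is a partial Harnack inequality of the type introduced by De Silva \cite{DS}.

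\begin{lem}\label{lem:osc}
If $N$ is large enough, there is $\alpha\in(0,1)$ such that $J(r)\le C\mu\rho^{1-\alpha}r^\alpha$ for all $r\ge N\delta$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:sup}, $J\le2\delta\le C\mu\rho$. By iteration, it is then enough to find $\theta\in(0,1)$ such that
\begin{equation}\label{eq:decay}
J(r/16)\le(1-\theta)J(r)+C\mu r\qquad\text{whenever }16N\delta\le r\le\rho .
\end{equation}
Write $a$, $b$, $J$ for the values at $r$. We may assume $J\ge N\mu r$, since otherwise \eqref{eq:decay} is trivial. We use the variables $\xi=(x-x_0)/r$ and $s=(t-t_0)/r^2$, and set
\[
\zeta:=\xi_n+\tfrac18-|\xi'|^2+s,\qquad\cR:=\{\zeta\ge0,\ \xi_n\le\tfrac18,\ s\le0\}.
\]
In $\cR$ we have $|\xi_n|\le\frac18$, $|\xi'|^2+|s|\le\frac14$ and $\zeta\le\frac14$. Also $Q_{r/16}^-(z_0)\subset\cR\subset Q_r^-(z_0)$, and $\zeta\ge\frac1{20}$ in the smaller cylinder.

If $N$ is large and $\rho_0$ is small, \eqref{eq:taylor} gives $\varphi>\delta$ in $Q_r^-(z_0)\cap\{\xi_n>\frac1{16}\}$. In this set $u>0$, so $w$ is caloric and $a\le w\le b$. At $(\xi,s)=(e_n/8,-1/2)$, one of $b-w$ and $w-a$ is at least $J/2$. By the parabolic Harnack inequality, there is $c_1=c_1(n)\in(0,1)$ such that
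\begin{equation}\label{eq:alt}
\text{either}\quad w\le b-c_1J\quad\text{or}\quad w\ge a+c_1J\qquad\text{on all of }\cR\cap\{\xi_n=\tfrac18\}.
\end{equation}

Let $c_2:=c_1e^{-n/2}$ and $h:=-c_2J(e^{2n\zeta}-1)$. Then $-c_1J\le h\le0$ in $\cR$, $h=0$ on $\{\zeta=0\}$, and
\[
\LL h=2n\,c_2Jr^{-2}e^{2n\zeta}\big(2n|\nb_\xi\zeta|^2-(2n-1)\big)>0 .
\]
In $\cR$ we also have $\partial_{x_n}h\le-2c_2J/r$ and $|\nb h|\le Cc_2J/r$. Since $J/r\le1/N$ and $\nb\varphi/|\nb\varphi|=e_n+O(r)$,
\[
|\nb\varphi+\nb h|\le|\nb\varphi|+\frac{\nb\varphi}{|\nb\varphi|}\cdot\nb h+C|\nb h|^2\le|\nb\varphi|-\frac{c_2J}{r}\Big(2-Cr-\frac CN\Big)\le|\nb\varphi|-c_2N\mu .
\]
So \eqref{eq:barrier} holds for $N$ large. According to the alternative in \eqref{eq:alt}, we apply part (a) or part (b) of Lemma \ref{lem:CP}; for the latter, note that $a-h\le a+J\le\delta$. We obtain
\[
J(r/16)\le J-c_2(e^{n/10}-1)J+C\delta^2 .
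\]
Since $\delta^2\le\mu r$, this is \eqref{eq:decay}.
\end{proof}

\subsection{The enthalpy at the front}

\begin{lem}\label{lem:final}
For every $z_0=(x_0,t_0)\in\Gamma$, we have $|S(z_0)-\tilde S(z_0)|\le C\rho\mu$.
\end{lem}

\begin{proof}
In \eqref{eq:diff}, the range $\sigma\le\delta^2$ contributes at most $C\delta$. Let $\delta^2<\sigma\le\rho^2$, and put $a_0:=a(N\delta)$. The function $\Delta G_\sigma$ is even and has zero mean, so its integral over $\{y_n>0\}$ vanishes. Therefore
\[
\big(\Delta P_\sigma E(t_0-\sigma)\big)(x_0)=\int\Delta G_\sigma(y)\,(E_1+E_2)\rd y,
\]
where, with all functions evaluated at $(x_0+y,t_0-\sigma)$,
\[
E_1:=u-(\varphi+a_0)_+,\qquad E_2:=(\varphi+a_0)_+-\varphi_+-a_0\chi_{\{y_n>0\}} .
\]
For every $r\ge N\delta$ we have $a(r)\le a_0\le b(r)$. Using \eqref{eq:trap} and Lemma \ref{lem:osc} with $r=N(|y|+\sqrt\sigma)$, we find $|E_1|\le C\mu\rho^{1-\alpha}(|y|+\sqrt\sigma)^\alpha$. Next, $|E_2|\le2\delta$, and by \eqref{eq:taylor}, $E_2=0$ unless $|y_n|\le C(\delta+|y|^2+\sigma)$. After scaling $y$ by $\sqrt\sigma$, these bounds give
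\[
\int|\Delta G_\sigma|\,|E_1|\le C\mu\rho^{1-\alpha}\sigma^{\alpha/2-1},\qquad\int|\Delta G_\sigma|\,|E_2|\le\frac{C\delta}{\sigma}\cdot\frac{\delta+\sigma}{\sqrt\sigma}.
\]
Integrating over $\delta^2<\sigma\le\rho^2$, we get $|S(z_0)-\tilde S(z_0)|\le C\mu\rho+C\delta$. We conclude by Lemma \ref{lem:sup}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:classical}]
Consider a point of $\Gamma$ at time $t_1+\tilde\rho^2$, with $0<\tilde\rho\le\rho$. If the value of $\delta$ corresponding to $\tilde\rho$ is zero, then $S=\tilde S$ at this point, as is also the case at time $t_1$. Otherwise we apply Lemma \ref{lem:final} with $\tilde\rho$ in place of $\rho$. Since $\mu$ is nondecreasing in $\rho$, we obtain $\sup_\Gamma|S-\tilde S|\le C\rho\mu$.

Together with Lemma \ref{lem:sup}, this gives $\mu\le C\rho\mu$. If $C\rho_0<1$, it follows that $\mu=0$, contradicting $\delta>0$. Hence \eqref{eq:ind} holds up to $t_0$. Because $\rho_0$ does not depend on $t_1$, finitely many steps reach any time less than $T$, and the time $T$ follows by continuity.
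\end{proof}

\begin{thebibliography}{99}

\bibitem{AX} B. Andrews, C. Xiong, \emph{Gradient estimates via two-point functions for elliptic equations on manifolds}, Adv. Math. 349 (2019).

\bibitem{AS} A. Audrito, T. Sanz-Perela, \emph{On the existence of solutions to some singular parabolic free boundary problems}, arXiv:2511.01987.

\bibitem{BCN} H. Berestycki, L. A. Caffarelli, L. Nirenberg, \emph{Uniform estimates for regularization of free boundary problems}, in Analysis and Partial Differential Equations, Dekker, 1990.

\bibitem{BNS} H. Berestycki, B. Nicolaenko, B. Scheurer, \emph{Traveling wave solutions to combustion models and their singular limits}, SIAM J. Math. Anal. 16 (1985).

\bibitem{BrLu} C.-M. Brauner, A. Lunardi, \emph{Instabilities in a two-dimensional combustion model with free boundary}, Arch. Ration. Mech. Anal. 154 (2000).

\bibitem{BuLu} J. D. Buckmaster, G. S. S. Ludford, \emph{Theory of Laminar Flames}, Cambridge University Press, 1982.

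\bibitem{CLW} L. A. Caffarelli, C. Lederman, N. Wolanski, \emph{Pointwise and viscosity solutions for the limit of a two phase parabolic singular perturbation problem}, Indiana Univ. Math. J. 46 (1997).

\bibitem{CV} L. A. Caffarelli, J. L. V\'azquez, \emph{A free-boundary problem for the heat equation arising in flame propagation}, Trans. Amer. Math. Soc. 347 (1995).

\bibitem{CX} P. Collet, J. Xin, \emph{Global existence and large time asymptotic bounds of $L^\infty$ solutions of thermal diffusive combustion systems on $\RR^n$}, Ann. Scuola Norm. Sup. Pisa 23 (1996).

\bibitem{DS} D. De Silva, \emph{Free boundary regularity for a problem with right hand side}, Interfaces Free Bound. 13 (2011).

\bibitem{DM} A. Ducrot, M. Marion, \emph{Two-dimensional travelling wave solutions of a system modelling near equi-diffusional flames}, Nonlinear Anal. 61 (2005).

\bibitem{EG} L. C. Evans, R. F. Gariepy, \emph{Measure Theory and Fine Properties of Functions}, CRC Press, 1992.

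\bibitem{FB} J. Fern\'andez Bonder, \emph{The high activation energy limit of an equidiffusional flame model: rate of convergence and a convergent front-following scheme}, arXiv:2611.38249.

\bibitem{FW} J. Fern\'andez Bonder, N. Wolanski, \emph{A free-boundary problem in combustion theory}, Interfaces Free Bound. 2 (2000).

\bibitem{GR} L. Glangetas, J.-M. Roquejoffre, \emph{Bifurcations of travelling waves in the thermo-diffusive model for flame propagation}, Arch. Rational Mech. Anal. 134 (1996).

\bibitem{HLV} M. A. Herrero, A. A. Lacey, J. J. L. Vel\'azquez, \emph{Global existence for reaction-diffusion systems modelling ignition}, Arch. Rational Mech. Anal. 142 (1998).

\bibitem{IL} H. Ishii, P.-L. Lions, \emph{Viscosity solutions of fully nonlinear second-order elliptic partial differential equations}, J. Differential Equations 83 (1990).

\bibitem{Kim} I. C. Kim, \emph{A free boundary problem arising in flame propagation}, J. Differential Equations 191 (2003).

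\bibitem{KW} D. Kriventsov, G. S. Weiss, \emph{Rectifiability, finite Hausdorff measure, and compactness for non-minimizing Bernoulli free boundaries}, Comm. Pure Appl. Math. 78 (2025); arXiv:2306.10131.

\bibitem{LRW} C. Lederman, J.-M. Roquejoffre, N. Wolanski, \emph{Mathematical justification of a nonlinear integro-differential equation for the propagation of spherical flames}, Ann. Mat. Pura Appl. 183 (2004).

\bibitem{LVW} C. Lederman, J. L. V\'azquez, N. Wolanski, \emph{Uniqueness of solution to a free boundary problem from combustion}, Trans. Amer. Math. Soc. 353 (2001).

\bibitem{MP} R. H. Martin, M. Pierre, \emph{Nonlinear reaction-diffusion systems}, in Nonlinear Equations in the Applied Sciences, Academic Press, 1992.

\bibitem{MS} B. J. Matkowsky, G. I. Sivashinsky, \emph{An asymptotic derivation of two models in flame theory associated with the constant density approximation}, SIAM J. Appl. Math. 37 (1979).

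\bibitem{PY} A. Petrosyan, N. K. Yip, \emph{Nonuniqueness in a free boundary problem from combustion}, J. Geom. Anal. 18 (2008).

\bibitem{Si} G. I. Sivashinsky, \emph{Diffusional-thermal theory of cellular flames}, Combust. Sci. Technol. 15 (1977).

\bibitem{W98} G. S. Weiss, \emph{Partial regularity for weak solutions of an elliptic free boundary problem}, Comm. Partial Differential Equations 23 (1998).

\bibitem{W03} G. S. Weiss, \emph{A singular limit arising in combustion theory: fine properties of the free boundary}, Calc. Var. Partial Differential Equations 17 (2003).

\end{thebibliography}

\end{document}
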